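\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}

\title{Skeleta of non-Archimedean analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the retraction theorem of Hrushovski--Loeser from quasi-projective varieties to analytic spaces with arbitrary singularities, in every characteristic. We prove that every good paracompact strictly analytic space admits a strong deformation retraction onto a locally finite polyhedral skeleton, and that the retraction can be made compatible with a given finite morphism. We also prove that every compact strictly analytic space, good or not, deformation retracts onto a finite skeleton.
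\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field which is complete for a non-trivial non-Archimedean absolute value. The topology of a compact analytic curve over $k$ is governed by a finite graph, its skeleton, onto which the curve retracts. For a finite morphism of curves, the skeleta and the retractions can be chosen compatibly. This fact underlies the radiality theorem of Temkin \cite{Tem} and its extension by Welliaveetil to definable sets and to families \cite{Wel18}.

A basic problem in the theory is whether analytic spaces of higher dimension also retract onto skeleta. Berkovich \cite{Ber99} proved this for generic fibres of polystable formal schemes. Hrushovski and Loeser \cite{HL} proved it for semi-algebraic subsets of quasi-projective varieties. Their theorem applies to quasi-smooth affinoid spaces, since these are algebraizable \cite{Elk}, and its compatibility with morphisms of varieties was studied in \cite{Wel21}.

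There are two obstacles to going further. A singular affinoid space need not be algebraizable (cf.\ \cite{GZ}). Moreover, the construction of \cite{HL} relies on a global fibration by curves, whereas a compact analytic space may have no non-constant meromorphic function. Ducros and Thuillier \cite{DT} have begun a study of skeleta with the homotopy type of general analytic spaces as a goal. In this article we construct retractions onto skeleta with no assumption of algebraicity or smoothness.

\subsection{Good spaces and finite morphisms}

All our analytic spaces are Hausdorff and strictly $k$-analytic. Recall that a space is \emph{good} if every point has an affinoid neighbourhood. Spaces without boundary are good. Examples are proper spaces, analytifications of separated schemes of finite type, and open subsets of these.

A subset of $\R_{\geq 0}^N$ is \emph{piecewise monomial}, or \emph{pm}, if it is a finite Boolean combination of sets $\{cx^\mu\leq c'x^\nu\}$ with $c,c'\in\R_{\geq0}$ and $\mu,\nu\in\mathbb{N}^N$. A map is pm if its graph is. A finite tuple $f$ of functions on an affinoid space $V$ defines a map $|f|:V\to\R_{\geq0}^N$, and preimages of pm sets under such maps are called \emph{semianalytic}. A subset of a good space is \emph{locally semianalytic} if it is semianalytic in an affinoid neighbourhood of each point of the space. Zariski closed subsets and compact analytic domains are examples.

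\begin{defi}\label{def skeleton}
A \emph{basic skeleton} of an affinoid space $V$ is a compact subset $S$ such that $|f|(S)$ is pm for every tuple $f$ of functions on $V$, and $|u|$ is injective on $S$ for some tuple $u$. Via $|u|$ we may speak of pm subsets of $S$ and pm maps on $S$; these notions do not depend on $u$.

A \emph{skeleton} of an analytic space is a locally finite union of basic skeleta $S_i$ of affinoid domains, such that each $S_i\cap S_j$ is pm in both $S_i$ and $S_j$ and inherits the same pm structure from both.
\end{defi}

Since pm sets are semi-algebraic, a skeleton is homeomorphic to a locally finite simplicial complex, compatibly with any locally finite family of pm subsets \cite[Chapter II, \S\S1 and 4]{DK}. A compact skeleton is a finite complex.

\begin{thm}\label{main good}
Let $\phi:X'\to X$ be a finite morphism of good paracompact analytic spaces and let $E_1,\dots,E_s$ be closed locally semianalytic subsets of $X'$. There exists a strong deformation retraction $H$ of $X$ onto a skeleton $\Sigma$ of dimension at most $\dim X$ with the following properties.
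\begin{enumerate}
\item The sets $\Sigma':=\phi^{-1}(\Sigma)$ and $\Sigma'\cap E_i$ are skeleta of $X'$.
\item The homotopy $H$ lifts to a strong deformation retraction $H'$ of $X'$ onto $\Sigma'$ which commutes with every automorphism of $X'$ over $X$.
\item The homotopy $H'$ maps each $E_i$ into itself at all times.
\end{enumerate}
\end{thm}

In particular, every proper rigid analytic space, viewed as a Berkovich space, strongly deformation retracts onto a finite polyhedron.

\subsection{Compact spaces}

Compact analytic spaces are the generic fibres of quasi-compact admissible formal schemes, or equivalently the quasi-compact quasi-separated rigid spaces \cite[\S1.6]{Ber93}. They need not be good or separated.

\begin{thm}\label{main compact}
Every compact analytic space $X$ contains a compact skeleton $\Sigma$ of dimension at most $\dim X$ which is a deformation retract of $X$. If $k$ has a countable dense subset, for instance if $k=\mathbb{C}_p$, then $\Sigma$ is a strong deformation retract.
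\end{thm}

The proof uses the following analytic version of the device of Jouanolou \cite{Jou} and Thomason \cite[\S4]{Wei}. No projectivity assumption is needed.

\begin{thm}\label{jouanolou}
For every compact analytic space $X$ there is a morphism $\pi:W\to X$, with $W$ affinoid, which is a trivial fibration in closed unit polydiscs over each member of a finite affinoid covering of $X$.
\end{thm}

Let us say what we do not prove. If $X$ is not good and $k$ has no countable dense subset, we do not know whether the homotopy of Theorem \ref{main compact} can be kept stationary on $\Sigma$. Our homotopies preserve the absolute values of prescribed functions on affinoid spaces, as in \cite{HL}, but globally we only claim that they preserve closed subsets. Non-strict spaces and trivially valued fields are not treated.

\subsection{Monotone retractions}

We first treat affinoid spaces (Theorem \ref{affinoid}). The plan of the induction is that of \cite[Chapter 11]{HL}: fibre by curves, retract the fibres, and lift a homotopy of the base with the help of a Galois cover. The notion of forward branching and the use of unique lifts also come from \cite{HL}. The flow on discs is due to Berkovich, and algebraization in one direction appears in the work of Gabber--Zavyalov \cite{GZ}.

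We add two ingredients. The first is that the forward branching of a family of curves can be located by the roots of one \emph{monic} polynomial (Proposition \ref{detection}). The fibrewise retraction is then continuous over the whole base, and the inflation and tropical homotopies of \cite{HL} are not needed.

The second is that the resulting retractions are \emph{monotone}: the absolute value of every analytic function is non-decreasing along them. This forces a retraction of an affinoid subdomain to fix the skeleton of the ambient space as soon as it preserves finitely many suitable functions (Lemma \ref{comparison}). We can therefore combine retractions built in unrelated coordinates, and this replaces the global fibration.

\subsection{Notation}

We write $\D$ for the closed unit disc and $\eta_{\alpha,r}$ for the seminorm $\sum c_\nu(T-\alpha)^\nu\mapsto\max|c_\nu|r^\nu$. Affinoid means strictly affinoid. Homotopies are parametrized by $I=[0,1]$ and start at the identity. A homotopy \emph{preserves} an analytic function $f$ if $|f|$ is constant along its paths.

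A \emph{model} is an algebraically closed valued extension of $k$, of arbitrary rank. By quantifier elimination in ACVF, all models satisfy the same sentences with parameters in $k$, and every embedding of models is elementary. A model is \emph{large} if it is spherically complete with value group $\R_{>0}$. Every real valued extension of $k$ embeds in a large model.

\section{Homotopies and piecewise monomial sets}

\subsection{Piecewise monomial sets}

On each coordinate stratum of $\R_{\geq0}^N$, the logarithm identifies pm sets with semilinear sets with rational slopes. Hence pm sets are stable under projection, and they admit cell decompositions. We use this in the following form. Let $M\to S$ be a coordinate projection of pm sets with finite fibres. Then $S$ has a finite partition into connected pm sets, over each of which $M$ is a finite disjoint union of graphs of continuous pm maps.

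\begin{lem}\label{selection}
In this situation every continuous section $S\to M$ is pm.
\end{lem}

\begin{proof}
Over each connected piece, the section coincides with one of the graphs.
\end{proof}

\subsection{Lifting homotopies}

Let $\phi:X\to Y$ be a proper map of locally compact Hausdorff spaces with finite fibres. A homotopy $H$ of $Y$ \emph{lifts uniquely} to $X$ if for every $x\in X$ the path $H(\phi(x),-)$ has exactly one continuous lift $\lambda_x$ starting at $x$. The next lemma is a topological form of \cite[Lemma 10.1.1]{HL}.

\begin{lem}\label{lifting}
If $H$ lifts uniquely, then $(x,t)\mapsto\lambda_x(t)$ is continuous and commutes with the homeomorphisms of $X$ over $Y$. If $H$ is a strong deformation retraction onto $\Sigma$, its lift is a strong deformation retraction onto $\phi^{-1}(\Sigma)$.
\end{lem}

\begin{proof}
Only continuity needs an argument. Let $x_i\to x$ along an ultrafilter. By properness $\lambda(t):=\lim\lambda_{x_i}(t)$ exists. Fix $t_0$ and a closed neighbourhood $U$ of $\lambda(t_0)$. There is an open neighbourhood $O$ of $H(\phi(x),t_0)$ such that $\phi^{-1}(O)$ has an open and closed subset $U'$ with $\lambda(t_0)\in U'\subset U$. Choose an interval $J$, open in $I$ and containing $t_0$, such that $H(\phi(x_i),J)\subset O$ for almost all $i$. By connectedness $\lambda_{x_i}(J)\subset U'$ for almost all $i$, so $\lambda(J)\subset U$. Thus $\lambda$ is continuous and equals $\lambda_x$. The same inclusions give joint continuity at $(x,t_0)$.
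\end{proof}

\subsection{Monotone retractions}

\begin{defi}
A strong deformation retraction $H$ of an affinoid space $X$ onto a subset $\Sigma$ is a \emph{monotone retraction} if the following hold.
\begin{enumerate}
\item For all $f\in\cO(X)$ and $x\in X$, the function $t\mapsto|f(H(x,t))|$ is non-decreasing.
\item There is a tuple $\gamma$ of functions preserved by $H$ such that $|\gamma|$ has finite fibres on $\Sigma$. We call $\gamma$ a \emph{gauge}.
\end{enumerate}
We say $H$ is \emph{adapted} to an affinoid domain $V\subset X$ if $V$ is a finite union of rational domains whose defining functions are preserved by $H$.
\end{defi}

By the Gerritzen--Grauert theorem, we can make $H$ adapted to $V$ by requiring it to preserve finitely many functions. In that case $H$ maps $V$ into itself, and (1) holds on $V$ for all $f\in\cO(V)$. Indeed, a function on a rational domain $\{|f_i|\leq|f_0|\}$ is a uniform limit of functions $h/f_0^\nu$ with $h\in\cO(X)$.

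\begin{lem}\label{comparison}
Let $H$ be a monotone retraction of $X$ onto $\Sigma$, with gauge $\gamma$, which is adapted to $V$. Let $H'$ be a monotone retraction of $V$ onto $\Sigma'$ which preserves $\gamma$.
\begin{enumerate}
\item We have $\Sigma\cap V\subset\Sigma'$.
\item Let $u$ be a tuple of functions on $V$ which contains $\gamma$. If $|u|$ is injective on $\Sigma'$ and $|u|(\Sigma')$ is pm, then $|u|(\Sigma\cap V)$ is pm.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\tau=H(-,1)$. Let $s\in\Sigma\cap V$ and $s_t=H'(s,t)$. The path $\tau(s_t)$ lies in a single fibre of $|\gamma|$ on $\Sigma$, so $\tau(s_t)=s$. For every $f\in\cO(X)$ we get
\[
|f(s)|\leq|f(s_t)|\leq|f(\tau(s_t))|=|f(s)|.
\]
Hence $s_t=s$, which proves (1).

Identify $\Sigma'$ with $|u|(\Sigma')$. Let $M$ be the set of $x\in\Sigma'$ such that $x'\leq x$ coordinatewise for all $x'\in\Sigma'$ sufficiently near $x$ with $|\gamma(x')|=|\gamma(x)|$. This is a pm set. The map $|\gamma|$ has finite fibres on $M$. Otherwise a fibre would contain an arc along which some coordinate is strictly increasing, contrary to the definition of $M$.

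If $s\in\Sigma\cap V$ and $x'\in\Sigma'$ is close to $s$ with $|\gamma(x')|=|\gamma(s)|$, then $\tau(x')=s$, and so $x'\leq s$ by monotonicity. Thus $\Sigma\cap V\subset M$. It follows that $\tau$ restricts to a continuous map $M\to M$ which preserves $|\gamma|$. By Lemma \ref{selection} this map is pm. Its set of fixed points is $\Sigma\cap V$.
\end{proof}

\section{Forward branching in families}

Fix $d,e\geq1$. For a tuple $a=(a_{ij})$, put
\[
F_a(T,w)=w^d+\sum_{0\leq i<d,\ 0\leq j\leq e}a_{ij}T^jw^i,
\]
and let $\Delta_a(T)$ be the discriminant with respect to $w$. We write $k[\mathbf a]$ for the polynomial ring in the coefficients.

Let $K$ be a model, let $a,\alpha$ have entries in $K$ and let $r\in|K|$. The \emph{fibre over $\eta_{\alpha,r}$} is the finite set of multiplicative seminorms $K[T,w]/(F_a)\to|K|$ extending $\eta_{\alpha,r}$. If $t$ realizes $\eta_{\alpha,r}$ in a larger model, these are the maps $h\mapsto|h(t,w_0)|$, where $w_0$ is a root of $F_a(t,-)$.

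\begin{rem}\label{definability}
By quantifier elimination, a condition on $t$ with parameters in $K$ and $|K|$ involves $t$ only through the absolute values of finitely many polynomials. These are given by the formula for $\eta_{\alpha,r}$. Hence statements about the values of polynomials of bounded degree on the fibre are first order, uniformly in all parameters.

In particular, suppose that $a$, $\alpha$ and a tuple $h$ of polynomials are defined over a $k$-algebra $B$. There are a tuple $b$ in $B$ and a pm set $M$ such that, for every $k$-homomorphism from $B$ to a large model, the set
\[
\{(r,|h(\xi)|): r\geq0,\ \xi\text{ over }\eta_{\alpha,r}\}
\]
is the fibre of $M$ over $|b|$.
\end{rem}

\subsection{Peak polynomials}

The first lemma is the Riemann--Roch argument of \cite[\S7.1]{HL}.

\begin{lem}\label{bounded}
Distinct points of a fibre are distinguished by a polynomial whose degree is bounded in terms of $d$ and $e$.
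\end{lem}

\begin{proof}
Put $D=d+e$ and $n=3D^2+3$, and suppose that two points agree on polynomials of degree at most $n$. Their kernels are generated in degree at most $D$, so they coincide. If the kernel is maximal we are done. Otherwise the two points are valuations on the function field of an irreducible plane curve of degree $\delta\leq D$ and genus $g\leq D^2$.

The multiplicative group of this field is generated by the functions $h$ with at most $g+1$ poles \cite[\S7.1]{HL}. Let $L$ be the space of functions given by polynomials of degree at most $n$. Then $\dim L\geq\delta n-D^2$. Counting poles gives $\dim(L+hL)\leq\delta n+g+2$. Hence $L\cap hL\neq0$, so the two valuations agree on $h$.
\end{proof}

A polynomial $g$ \emph{peaks} at a point $\xi$ of a fibre if $|g(\xi)|>0$ and $|g(\xi)|>|g(\xi')|$ for every other point $\xi'$ of that fibre. By Lemma \ref{bounded} this is a first order condition.

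\begin{lem}\label{peaks}
There exist an integer $N$ and a monic polynomial $\Theta\in k[\mathbf a][U]$ with the following property. For all $K$, $a$ and $r$, and every $\xi$ over $\eta_{0,r}$, some polynomial of degree at most $N$, all of whose coefficients are roots of $\Theta(a,U)$, peaks at $\xi$.
\end{lem}

\begin{proof}
For fixed $(N,\Theta)$ this is a first order condition on $(a,r)$. We may assume $U$ divides $\Theta$, and then the condition becomes weaker when we increase $N$ or replace $\Theta$ by a multiple. By compactness it suffices to find $(N,\Theta)$ for one given triple $(K,a,r)$. Let $K_0$ be the algebraic closure of $k(a)$ in $K$. It is enough to find peak polynomials over $K_0$, since after scaling their coefficients are integral over $k[a]$. For $r=0$ we use Lagrange interpolation.

For $r>0$ we use a theorem of Ducros \cite[Th\'eor\`eme 2.8]{Duc}: if $K_0$ is an algebraically closed valued field and $L$ is a finite extension of $K_0(T)$, then a finite subset of $L$ separates the extensions of every Gauss valuation, and continues to do so after any extension of the valued field $K_0$. We apply it to the irreducible factors of $F_a$. It shows that the points of the fibre have distinct restrictions to $K_0[T,w]$.

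Distinct extensions of one valuation of $K_0(T)$ to a finite extension have incomparable valuation rings. By \cite[VI, \S7.1]{Bou} and the Chinese remainder theorem, some element of $K_0(T)[w]$ has absolute value $1$ at $\xi$ and less than $1$ at the other points of the fibre. We conclude by clearing its denominator in $K_0[T]$.
\end{proof}

Let $K$ be large and let $C_a$ be the analytic curve $F_a=0$ over $K$. For $|\alpha|\leq1$, let $\Gamma(a,\alpha)\subset C_a$ be the preimage of the segment $\{\eta_{\alpha,r}:0\leq r\leq1\}$. We call $r$ the \emph{level}. Lemma \ref{peaks}, applied to $F_a(T+\alpha,w)$, gives a finite tuple $g$ which separates the points at every level. So $(r,|g|)$ identifies $\Gamma(a,\alpha)$ with a compact pm set with finite fibres over $[0,1]$.

Thus $\Gamma(a,\alpha)$ is a finite graph, and the level is strictly monotone on each edge. Finite flat morphisms are open, so at least one edge goes upward from each point of level less than $1$. We say that the graph \emph{branches} at level $r$ if at least two edges go upward from some point of level $r$. This is the forward branching of \cite[\S7.4]{HL}.

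\subsection{Bad discs}

\begin{lem}\label{newton}
Let $B$ be a reduced affinoid algebra. Let $F,\widetilde F\in B^\circ[w]$ be monic of degree $d$, and let $\Delta$ be the discriminant of $F$. Suppose that $\widetilde F-F\in\epsilon\Delta^2B^\circ[w]$ for a scalar $\epsilon$ with $0<|\epsilon|<1$. Then $B[1/\Delta][w]/(F)$ and $B[1/\Delta][w]/(\widetilde F)$ are isomorphic $B$-algebras. The two discriminants have the same absolute value wherever $\Delta\neq0$.
\end{lem}

\begin{proof}
In $R=B^\circ[w]/(F)$ we can write $\Delta=h\,\partial_wF$. Taylor's formula gives
\[
\widetilde F(w+\Delta z)=\Delta\,\partial_wF\cdot\bigl(\epsilon c_0+(1+\epsilon c_1)z+z^2c_2(z)\bigr)
\]
with $c_0,c_1\in R$ and $c_2\in R[z]$. By Hensel's lemma the last factor has a root $z\in\epsilon R$. This defines a map $B[w]/(\widetilde F)\to B[w]/(F)$. At a geometric point where $\Delta\neq0$, the roots of $F$ are at mutual distance at least $|\Delta|$, and each is moved by less than $|\Delta|$. They are therefore sent bijectively and isometrically to the roots of $\widetilde F$. Both assertions follow.
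\end{proof}

\begin{defi}
Let $K$ be large and suppose that $|a_{ij}|\leq1$, $|\alpha|\leq1$ and $r<1$. The closed disc $B(\alpha,r)$ is \emph{bad for $a$} if it contains no zero of $\Delta_a$ and $\Gamma(a,\alpha)$ branches at level $r$.
\end{defi}

For $B=B(\alpha,r)$ we write $|Q|_B$ for $\eta_{\alpha,r}(Q)$. The essential point of the next proposition is the lower bound, which will allow us to make the $Q_j$ monic.

\begin{prop}\label{detection}
There exist $Q_1,\dots,Q_l\in k[\mathbf a,T]$, $c\in k^*$ and $M\in\mathbb N$ with the following property. If $B$ is bad for $a$, then for some $j$ the polynomial $Q_j(a,T)$ has a zero in $B$ and
\[
|Q_j(a,T)|_B>|c|\cdot|\Delta_a|_B^M .
\]
\end{prop}

\begin{proof}
In the coordinates $(r,|g|)$ above, branching at level $r$ means that there is a point of level $r$ every neighbourhood of which contains two points of the same level $r'>r$. By Lemma \ref{peaks} and Remark \ref{definability}, badness is therefore given by a formula. We use this formula to define badness in every model.

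Let $B=B(\alpha,r)$ be bad for $a$, and put $\delta=|\Delta_a|_B\leq1$. We claim the following.
\begin{enumerate}
\item[(a)] We have $r\geq\delta^2$.
\item[(b)] If $|a_{ij}-a'_{ij}|<\delta^2$ for all $i,j$, then $B$ is bad for $a'$.
\item[(c)] At most $d+(d+e)^2$ discs are bad for $a$.
\end{enumerate}
These statements are first order, so we may check them in a large model. The function $|\Delta_a|$ is constant on a disc slightly larger than $B$. On that disc we apply Lemma \ref{newton}. Taking $\widetilde F=F_{a'}$ gives (b). If $r<\delta^2$, taking $\widetilde F=F_a(\alpha,w)$ shows that the cover splits, which gives (a).

For (c), take finitely many bad discs and join their maximal points to $\eta_{0,1}$. Let $\Gamma$ be the preimage of the resulting tree. It contains no rigid point, so it embeds in the normalization of the reduced curve. Hence $b_1(\Gamma)$ is at most the sum of the genera of the components \cite[\S4.3]{Ber90}, and so at most $(d+e)^2$. Let $n(v)$ be the number of upward edges at a vertex $v$. Then
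\[
\sum_v(n(v)-1)=b_1(\Gamma)-b_0(\Gamma),
\]
and $n(v)\geq1$ except at the at most $d$ vertices over $\eta_{0,1}$. This proves (c).

By compactness, it now suffices to find one triple $(Q,c,M)$ for one given bad disc $B$ in one model $K$. Let $\Lambda$ be the convex subgroup of $|K^*|$ generated by $|k^*|$ and $\delta$. Let $R$ be the valuation ring of elements whose absolute value is bounded by an element of $\Lambda$, and let $\mathfrak p$ be its maximal ideal. Choose a maximal subfield $K_1$ of $R$ containing $k$. It is algebraically closed, and by maximality $R/\mathfrak p$ is algebraic over it. Hence $R=K_1\oplus\mathfrak p$.

Let $a'$ be the tuple in $K_1$ which is congruent to $a$ modulo $\mathfrak p$. By (b), $B$ is bad for $a'$. The algebraic closure $K_0\subset K_1$ of $k(a')$ is an elementary submodel of $K$. So by (c), $B$ contains a point $\beta\in K_0$. Choose $Q\in k[\mathbf a,T]$ such that $Q(a',T)$ is non-zero and vanishes at $\beta$.

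The non-zero Taylor coefficients of $Q(a',T)$ at $\beta$ lie in $K_1^*$, so their absolute values lie in $\Lambda$. By (a) we have $r\in\Lambda$. Hence $|Q(a',T)|_B\in\Lambda$. On the other hand $Q(a,T)-Q(a',T)$ has coefficients in $\mathfrak p$, so its norm on $B$ is smaller than every element of $\Lambda$. By the Newton polygon, $Q(a,T)$ has a zero in $B$, and $|Q(a,T)|_B\in\Lambda$. Finally, every element of $\Lambda$ exceeds $|c|\delta^M$ for suitable $c$ and $M$.
\end{proof}

\section{Retractions of affinoid spaces}

\begin{thm}\label{affinoid}
Let $\phi:X\to\D^n$ be a finite morphism and let $\cF\subset\cO(X)$ be a finite set. There exists a strong deformation retraction $H$ of $\D^n$ onto a subset $\Sigma$ with the following properties.
\begin{enumerate}
\item The homotopy $H$ lifts uniquely to $X$.
\item The lift is a monotone retraction. It preserves $\cF$ and has a gauge consisting of $n$ functions.
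\item The set $\Sigma_X:=\phi^{-1}(\Sigma)$ is a basic skeleton of $X$.
\end{enumerate}
\end{thm}

The proof occupies this section. We argue by induction on $n$, the case $n=0$ being trivial. We may assume that $X$ is reduced and, after adding a copy of $\D^n$, that $\phi$ is surjective.

\subsection{Algebraization in one direction}

Let $\cT=\cO(\D^n)$. The algebra $\cO(X)\otimes_{\cT}\mathrm{Frac}(\cT)$ is a product of fields. Choose a generator $w$ of its maximal \'etale subalgebra. After scaling $w$, its minimal polynomial $F_0$ lies in $\cT^\circ[w]$. The discriminant $\Delta_0$ of $F_0$ is non-zero. There are a non-zero $\delta\in\cT$ and a power $q$ of the characteristic exponent of $k$ such that $\cT[1/\delta][w]/(F_0)$ is a subring of $\cO(X)[1/\delta]$ containing all $q$-th powers.

Choose an equation of integral dependence over $\cT$ for each element of $\cF$. Consider the non-zero coefficients of these equations together with $\delta$ and $\Delta_0$. After an automorphism of $\D^n$, each of these functions is the product of a unit and a Weierstrass polynomial $P_\mu$ in the last variable $T$ \cite[\S5.2]{BGR}. Units of $\cT$ have constant absolute value. We write $\D^n=Y\times\D$ and put
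\[
A=\cO(Y),\qquad P=T\prod_\mu P_\mu,\qquad Z=\{P=0\},\qquad X_Z=\phi^{-1}(Z).
\]
Both $Z$ and $X_Z$ are finite over $Y$.

Divide the coefficients of $F_0$ by $P^2$ and approximate the quotients by polynomials in $T$. This gives a monic polynomial $F\in A^\circ[T][w]$ with $F-F_0\in\epsilon\Delta_0^2\cT^\circ[w]$ and $|\epsilon|<1$. Write $F=F_a$ with $a$ in $A^\circ$, and let $C$ be the finite cover of $\D^n$ defined by $F=0$. By Lemma \ref{newton} we obtain an inclusion
\begin{equation}\label{inclusion}
\cO(C)[1/P]\subset\cO(X)[1/P]
\end{equation}
whose image contains all $q$-th powers. In particular $X$ and $C$ are homeomorphic over $\D^n\smallsetminus Z$. Moreover $|\Delta_a|=|\Delta_0|$ outside $Z$.

Let $Q_j$, $c$ and $M$ be given by Proposition \ref{detection}. Choose $M'\geq M$ with $M'\deg P>\deg_TQ_j$ for all $j$. Choose $c'\in k^*$ such that $|c'P^{M'}|\leq|c\Delta_a^M|$ outside $Z$. The polynomial
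\[
\Pi=P\prod_j\bigl(P^{M'}+Q_j(a,T)/c'\bigr)\in A[T]
\]
is monic. If $Q_j(a,T)$ has a zero in a disc $B$ and $|Q_j(a,T)|_B>|c'P^{M'}|_B$, then $Q_j(a,T)+c'P^{M'}$ has a zero in $B$ as well. Proposition \ref{detection} therefore gives the following.
\begin{itemize}
\item[$(*)$] Let $K$ be large, $y\in Y(K)$ and $\alpha\in\D(K)$. Let $\rho$ be the distance from $\alpha$ to the nearest root of $\Pi(y,T)$. Then $\Gamma(a(y),\alpha)$ does not branch at any level less than $\rho$.
\end{itemize}
Note that $\rho\leq1$, because $0$ is a root of $\Pi$.

\subsection{The homotopy along the fibres}\label{fibres}

For $x\in Y\times\D$ and $s\in[0,1]$ define a point $x_s$ by
\[
|f(x_s)|=\max_\nu|\partial^{(\nu)}f(x)|\,s^\nu,
\]
where the $\partial^{(\nu)}$ are the Hasse derivatives with respect to $T$. It depends continuously on $(x,s)$. If $x$ is the image of a $K$-point $(y,\alpha)$, then $x_s$ is the image of the point $\eta_{\alpha,s}$ of the fibre $\D_K$ over $y$.

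The number $\rho$ in $(*)$ is the smallest absolute value of a root of the monic polynomial $\sum_\nu\partial^{(\nu)}\Pi(x)U^\nu$. It is therefore a continuous function $\rho(x)$. Put
\[
H^1(x,t)=x_{t\rho(x)}.
\]
This is a strong deformation retraction over $Y$. Its image $\Upsilon$ consists of the images of the points $\eta_{\beta,r}$, where $\beta$ is a root of $\Pi(y,T)$ in the unit disc and $0\leq r\leq1$. It preserves every monic divisor of $\Pi$, and it fixes the zeros of $\Pi$.

\begin{lem}\label{first}
The homotopy $H^1$ lifts uniquely to $C$. For every $f\in\cO(C)$, the function $|f|$ is non-decreasing along the lifts.
\end{lem}

\begin{proof}
We may assume that $\rho=\rho(x)>0$. Let $z$ be a point of $C$ with values in a large model $K$, lying over a point $(y,\alpha)$ with image $x$. Put $\Gamma=\Gamma(a(y),\alpha)$. By $(*)$, each point of $\Gamma$ of level less than $\rho$ is the origin of a unique upward path to level $\rho$. Let $\lambda_z:[0,\rho]\to C$ be the image of the upward path from $z$. It lifts $s\mapsto x_s$.

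By uniqueness of upward paths, $\lambda_z$ does not change when $K$ is extended. Two field-valued points with the same image in $C$ become equal under suitable embeddings in a large model. Hence $\lambda_z$ depends only on the image of $z$ in $C$.

Now let $\xi\in\Gamma$ have level $s<\rho$, and realize $\xi$ by a point $z'$ over a large extension of $K$. The upward path from $z'$ projects to a path in $\Gamma$ which stays at $\xi$ until time $s$ and then goes upward. So the image in $C$ of the upward path from $\xi$ is $\lambda_{z'}|_{[s,\rho]}$. It depends only on the image of $\xi$ in $C$.

Let $\lambda$ be any continuous lift of $s\mapsto x_s$ and let $s_0<\rho$. The points of $\Gamma$ of level $s$ map onto the fibre of $C$ over $x_s$. For $s$ slightly larger than $s_0$, each of them lies on the upward path from one of the finitely many points $\xi$ of level $s_0$. By continuity, $\lambda(s)$ can only come from a point $\xi$ whose image is $\lambda(s_0)$. So $\lambda(s_0)$ determines $\lambda$ immediately to the right of $s_0$. This proves uniqueness.

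For monotonicity, fix $s<\rho$ and let $B=B(\alpha,s)\subset\D_K$. Since $K$ is large, every point of $B$ has the form $\eta_{\alpha',r}$. By $(*)$, the upward contraction of $B$ to $\eta_{\alpha,s}$ lifts uniquely to the preimage of $B$ in $C_{a(y)}$. By Lemma \ref{lifting}, the connected component of $z$ in this preimage contains exactly one point over $\eta_{\alpha,s}$. The component is finite and flat over $B$, so every function attains its maximum at that point. As the component contains the upward path from $z$ up to level $s$, the assertion follows.
\end{proof}

\subsection{The homotopy along the base}\label{base}

Let $\beta_0=0,\beta_1,\dots$ be the roots of $\Pi$ in an algebraic closure of $\mathrm{Frac}(A)$. Write $F(T+\beta_i,w)=F_{a^{(i)}}(T,w)$. With $N$ and $\Theta$ as in Lemma \ref{peaks}, let $A'$ be the finite $A$-algebra generated by the $\beta_i$ and the roots of all the $\Theta(a^{(i)},U)$. Put $Y'=\mathcal M(A')$ and $C'=C\times_YY'$.

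The extension $\mathrm{Frac}(A')/\mathrm{Frac}(A)$ is normal. Since $A$ is integrally closed, its automorphism group $G$ acts transitively on the geometric fibres of $Y'\to Y$ \cite[V, \S2.3]{Bou}. So, as topological spaces, $Y\times\D=(Y'\times\D)/G$ and $C=C'/G$.

For $y'\in Y'$ with $|\beta_i(y')|\leq1$ and $r\in[0,1]$, let $e_i(y',r)\in Y'\times\D$ be the point $\eta_{\beta_i(y'),r}$ of the fibre over $y'$. The maps $e_i$ are continuous, and their images cover the preimage $\Upsilon'$ of $\Upsilon$. We have $e_i(y',r)=e_j(y',r')$ if and only if $r=r'\geq|(\beta_i-\beta_j)(y')|$.

Let $g$ be the tuple of all polynomials of degree at most $N$ in $T-\beta_i$ and $w$ whose coefficients are roots of $\Theta(a^{(i)},U)$, for all $i$. By Lemma \ref{peaks}, it contains a peak polynomial for every point of $C'$ over every $e_i(y',r)$. By Remark \ref{definability}, there is a tuple $b$ in $A'$ such that the set of values of $|g|$ on this fibre depends only on $i$, $r$ and $|b(y')|$.

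Apply the induction hypothesis to
\[
Y\sqcup Y'\sqcup Z\sqcup X_Z\longrightarrow Y
\]
and to the functions $b$ and $\beta_i-\beta_j$ on $Y'$. We obtain a retraction of $Y$ onto a set $\Sigma_Y$, with a gauge $\gamma_Y$. We write $y'_t$ for the lifted path from $y'\in Y'$. The formula
\[
(e_i(y',r),t)\longmapsto e_i(y'_t,r)
\]
defines a homotopy of $\Upsilon'$. It is well defined because the $\beta_i-\beta_j$ are preserved, and it is continuous by compactness. It is $G$-equivariant by uniqueness of lifts. It therefore descends to a strong deformation retraction $H^2$ of $\Upsilon$ onto the part $\Sigma$ of $\Upsilon$ which lies over $\Sigma_Y$. At $e_i(y',r)$ we have $|T-\beta_j|=\max(r,|\beta_i-\beta_j|)$, so $H^2$ preserves every monic divisor of $\Pi$.

\begin{lem}\label{second}
The homotopy $H^2$ lifts uniquely to the preimage of $\Upsilon$ in $C$. For every $f\in\cO(C)$, the function $|f|$ is non-decreasing along the lifts.
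\end{lem}

\begin{proof}
Consider a path $p(t)=e_i(y'_t,r)$. The map $|g|$ identifies the fibre of $C'$ over $p(t)$ with a finite set which does not depend on $t$. By compactness, the pull-back of $C'$ along $p$ is the product of $I$ with this finite set. So $p$ has a unique lift to $C'$ from each starting point, and $|g|$ is constant along it. Projecting to $C$ proves the existence of lifts.

Let $\lambda$ be any lift to $C$ of the image of $p$. Paths lift along the quotient of a Hausdorff space by a finite group \cite[Theorem II.6.2]{Bre}. So $\lambda$ lifts to a path $\lambda'$ in $C'$, starting at any chosen point over $\lambda(0)$ and $p(0)$. The projection of $\lambda'$ to $Y'$ is $y'_t$, by uniqueness. Its projection to $\Upsilon'$ is therefore contained in the union of the paths $e_j(y'_t,r)$. Any two of these either coincide or differ at all times, so this projection is $p$. Thus $\lambda'$, and hence $\lambda$, is determined by its starting point.

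If $h=\sum h_\nu(T-\beta_i)^\nu\in A'[T]$, then $|h(p(t))|=\max|h_\nu(y'_t)|r^\nu$ is non-decreasing by induction. By density the same holds for all $h\in\cO(Y'\times\D)$. For $f\in\cO(C')$, let $m_f(t)$ be the maximum of $|f|$ on the fibre over $p(t)$. It equals $\max_j|c_j(p(t))|^{1/j}$, where $U^d+c_1U^{d-1}+\dots+c_d$ is the characteristic polynomial of $f$. So $m_f$ is non-decreasing.

Finally, let $\xi_t$ be a lift of $p$ and let $g_0$ be a member of $g$ which peaks at $\xi_0$. It peaks at every $\xi_t$, and
\[
|f(\xi_t)|=\lim_{\nu\to\infty}m_{fg_0^\nu}(t)\,/\,|g_0(\xi_0)|^\nu .
\]
This is a limit of non-decreasing functions.
\end{proof}

Let $H$ be $H^1$ followed by $H^2$. We now verify assertions (1) and (2) of the theorem. Since $H$ preserves $P$, each of its paths either lies in $Z$ or avoids $Z$. Outside $Z$, unique lifting and monotonicity follow from Lemmas \ref{first} and \ref{second} and from \eqref{inclusion}. On $Z$, the homotopy $H^1$ is stationary and $H^2$ is the unique lift of the homotopy of $Y$. So over $Z$ both properties follow from the induction hypothesis for $X_Z\to Y$.

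The homotopy $H$ preserves the $P_\mu$, and hence the coefficients of the equation of each $f\in\cF$. Along a lift, $|f|$ thus takes finitely many values, and so it is constant. Lastly, $|\Pi(e_i(y',r))|$ is strictly increasing in $r$. Hence $(\gamma_Y,\Pi)$ is a gauge.

\subsection{The image is a skeleton}

We write $\Sigma_C$, $\Sigma_{C'}$ for the preimages of $\Sigma$, and $\Sigma_{Y'}$ for the preimage of $\Sigma_Y$. By induction, $\Sigma_{Y'}$ and $\Sigma_X\cap X_Z$ are basic skeleta of $Y'$ and $X_Z$. By Remark \ref{definability}, $|h|(\Sigma_{C'})$ is then pm for every tuple $h$ in $A'[T,w]$. Hence $|h|(\Sigma_C)$ is pm for every tuple $h$ in $A[T,w]$.

Let $h=(h_1,\dots,h_m)$ consist of a tuple in $A'$ which embeds $\Sigma_{Y'}$, the polynomials $T-\beta_i$, and $g$. Then $|h|$ is injective on $\Sigma_{C'}$. Consider the coefficients of
\[
\prod_{\sigma\in G}\Bigl(1+\sum_jU_j\,\sigma(h_j)\Bigr)
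\]
as a polynomial in the $U_j$. They are $G$-invariant, so suitable powers of them form a tuple $h'$ in $A[T,w]$. By multiplicativity of Gauss norms, $|h'(\xi)|$ determines the function
\[
\Psi(z)=\prod_{\sigma\in G}\max\bigl(1,\max_jz_j|h_j(\sigma\xi)|\bigr),\qquad z\in\R_{>0}^m .
\]
The left derivative of $s\mapsto\log\Psi(\exp(s)z)$ at $0$ counts the $\sigma$ for which $|h(\sigma\xi)|$ lies outside the box $\prod_j[0,1/z_j]$. These numbers determine the set of vectors $|h(\sigma\xi)|$, and hence the orbit of $\xi\in\Sigma_{C'}$. So $|h'|$ is injective on $\Sigma_C$.

Call $f\in\cO(X)$ \emph{algebraic} if outside $X_Z$ it agrees, via \eqref{inclusion}, with an element of $A[T,w,1/P]$. Every tuple of algebraic functions has pm image on $\Sigma_X$, as we see by treating $X_Z$ and its complement separately. For large $\nu$, the entries of $P^\nu h'$ extend to algebraic functions.

Moreover, the $q$-th power of any function on $X_Z$ extends to an algebraic function. To see this, extend the function to $f\in\cO(X)$ and write $f^q=f_0/P^\nu$ outside $X_Z$, with $f_0\in\cO(C)$. By Weierstrass division, $f_0=f_1+P^{\nu'}f_2$ with $f_1\in A[T,w]$ and $f_2\in\cO(C)$. Since $\cO(C)$ is finite over $\cT$, we can choose $\nu'$ in advance so large that $P^{\nu'-\nu}f_2$ comes from $P\cO(X)$. Then $f^q-P^{\nu'-\nu}f_2$ is the required extension.

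We conclude that there is a tuple $u_0$ of algebraic functions, containing $P$ and the $P_\mu$, such that $|u_0|$ is a homeomorphism from $\Sigma_X$ onto a pm set. For $f\in\cF$, the Newton polygon of its equation restricts $|f|$ to finitely many values, which depend on the $|P_\mu|$ in a pm way. By Lemma \ref{selection}, $|f|$ is a pm function of $|u_0|$. We have proved the following.
\begin{itemize}
\item[$(**)$] There is a tuple $u$ containing $\cF$ such that $|u|$ is injective on $\Sigma_X$ and $|u|(\Sigma_X)$ is pm.
\end{itemize}

Now let $f$ be an arbitrary tuple of functions on $X$, and let $\gamma$ be the gauge found above. Repeat the whole construction with $(\gamma,f)$ in place of $\cF$. This gives a second monotone retraction of $X$, which satisfies $(**)$. Lemma \ref{comparison} with $V=X$ shows that $|f|(\Sigma_X)$ is pm. This completes the proof of Theorem \ref{affinoid}. \qed

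\begin{cor}\label{affinoid cor}
Let $V'\to V$ be a finite morphism of affinoid spaces. There is a monotone retraction of $V$ onto a basic skeleton of dimension at most $\dim V$ which lifts uniquely to a monotone retraction of $V'$ onto a basic skeleton. Both can be chosen to preserve given finite sets of functions.
\end{cor}

\begin{proof}
Choose a Noether normalization $V\to\D^n$ and apply Theorem \ref{affinoid} to $V\sqcup V'\to\D^n$. The bound on the dimension follows from the existence of a gauge of length $n$.
\end{proof}

\section{Retractions of good spaces}

\subsection{Compatible local retractions}

Let $\phi:X'\to X$ be a finite morphism of analytic spaces. Let $(V_j)$ be a locally finite family of affinoid domains of $X$. For a non-empty finite set of indices $J$, put $V_J=\bigcap_{j\in J}V_j$. We assume that every $V_J$ is affinoid.

\begin{lem}\label{system}
There exist monotone retractions $H_J$ of $V_J$ onto basic skeleta $\Sigma_J$, with unique lifts to $\phi^{-1}(V_J)$ as in Corollary \ref{affinoid cor}, which preserve prescribed finite sets of functions and satisfy the following for all $J\subset L$.
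\begin{enumerate}
\item The retraction $H_J$ is adapted to $V_L$.
\item The set $\Sigma_J\cap V_L$ is a pm subset of $\Sigma_L$.
\end{enumerate}
Moreover, any union $\bigcup_JS_J$ of closed pm subsets $S_J\subset\Sigma_J$ is a skeleton of $X$. The analogous statements hold in $X'$.
\end{lem}

\begin{proof}
We choose $H_J$ by induction on the cardinality of $J$. We require it to be adapted to $V_L$ for the finitely many $L\supset J$ with $V_L\neq\emptyset$, and to preserve the gauges of the $H_{J'}$ with $J'\subsetneq J$. We impose the same conditions on its lift. This amounts to preserving finitely many functions. Assertion (2) now follows from Lemma \ref{comparison}.

The inclusion $\Sigma_J\cap V_L\to\Sigma_L$ is pm, because the absolute values of functions on $V_J$ are pm on $\Sigma_L$. We can therefore compute $S_J\cap S_{J'}$ inside $\Sigma_{J\cup J'}$, and this gives the condition of Definition \ref{def skeleton}.
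\end{proof}

\subsection{Gluing}

We now prove the first theorem of the introduction.

\begin{proof}[Proof of Theorem \ref{main good}]
Cover $X$ by the interiors of affinoid domains over whose preimages the $E_i$ are semianalytic. Since $X$ is paracompact and locally compact, star refinement gives a locally finite family of affinoid domains $V_j$ and continuous functions $v_j:X\to[0,1]$ with the following properties.
\begin{itemize}
\item Each $V_j$, together with all the $V_i$ which meet it, lies in one of the original affinoid domains. In particular the $V_J$ are affinoid.
\item The support of $v_j$ lies in the topological interior of $V_j$, and the sets $\{v_j=1\}$ cover $X$.
\item On $V_j$, the function $v_j$ is the minimum of finitely many functions $\theta(|f|)$, where $f\in\cO(V_j)$ and $\theta$ is continuous, piecewise affine and constant near $0$.
\end{itemize}
On a rational domain of $V_J$ contained in $V_j$, we can replace each such $f$ by a close enough quotient of functions on $V_J$ without changing $\theta(|f|)$. So the sets $\{v_j\geq c\}\cap V_J$ are semianalytic, and $v_j|_{V_J}$ is determined by the absolute values of finitely many functions on $V_J$. We apply Lemma \ref{system} in such a way that every $H_J$ leaves all the $v_j$ invariant and its lift preserves the functions defining the $E_i$. Put
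\begin{align*}
\Sigma&=\bigcup_J\{x\in\Sigma_J: v_j(x)=1\text{ for all }j\in J\},\\
\Sigma^+&=\bigcup_J\{x\in\Sigma_J: v_j(x)\geq1/2\text{ for all }j\in J\}.
\end{align*}
These are skeleta of dimension at most $\dim X$. Their preimages in $X'$ are skeleta, and so are the intersections of these preimages with the $E_i$. This gives assertion (1).

\emph{Step 1: retracting a neighbourhood of $\Sigma$ in $\Sigma^+$.}
By cell decomposition, we can triangulate $\Sigma^+$ so that over each open simplex $\phi$ is a trivial finite covering and each $E_i$ is a union of sheets. After subdivision we may assume that $\Sigma$ is a full subcomplex. Let $\mathcal N\subset\Sigma^+$ be its open star. The straight line homotopy is a strong deformation retraction of $\mathcal N$ onto $\Sigma$.

Each path of this homotopy stays in one open simplex for $t<1$. It therefore has a unique lift on $[0,1)$ from each starting point. The limit set of the lift as $t\to1$ is a non-empty connected subset of a finite fibre, so the lift extends to $t=1$. By Lemma \ref{lifting} we obtain a strong deformation retraction of $\phi^{-1}(\mathcal N)$ onto $\Sigma'$ which commutes with automorphisms over $X$. It maps each closed set $E_i\cap\phi^{-1}(\mathcal N)$ into itself.

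\emph{Step 2: deforming $X$ into $\mathcal N$.}
By compactness and local finiteness there are numbers $\epsilon_j\in(0,1/2]$ such that, for every $J$,
\begin{equation}\label{thin}
\{x\in\Sigma_J: v_j(x)\geq1-\epsilon_j\text{ for all }j\in J\}\subset\mathcal N .
\end{equation}
Define continuous functions on $X$ by
\[
w_j=\max\Bigl(0,1-\frac{1-v_j}{\epsilon_j}\Bigr),\qquad
\kappa_J=\max\Bigl(0,\min_{j\in J}w_j-\max_{i\notin J}w_i\Bigr),\qquad
\tau_J=\frac{\kappa_J}{\max_L\kappa_L},
\]
where an empty maximum is $0$. The set $J(x)=\{j:v_j(x)=1\}$ is non-empty and $\kappa_{J(x)}(x)>0$, so the denominator does not vanish. If $\tau_J(x)>0$, then $J=\{j:w_j(x)>c\}$ for some $c\in[0,1)$. Hence the sets $J$ with $\tau_J(x)>0$ form a chain, and they all contain $J(x)$. At least one of them has $\tau_J(x)=1$.

Put $\Phi^J_t(x)=H_J(x,t\tau_J(x))$ for $x\in V_J$, and $\Phi^J_t(x)=x$ elsewhere. This is continuous, because the support of $\tau_J$ lies in the interior of $V_J$. Let $\Phi_t$ be the composite of all the $\Phi^J_t$, applied in order of increasing cardinality of $J$. Each factor leaves every $\tau_L$ invariant. So the only factors which act on $x$ are those in the chain attached to $x$. On a relatively compact open set only finitely many factors act. Thus $\Phi$ is a well defined continuous homotopy.

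Suppose $x\in\Sigma$. Then $x\in\Sigma_{J_0}$ for some $J_0\subset J(x)$. Every $J$ in the chain of $x$ contains $J_0$, so $x\in\Sigma_J$ by Lemma \ref{system}(2). Hence $\Phi$ is stationary on $\Sigma$.

Now let $x$ be arbitrary and choose $J$ with $\tau_J(x)=1$. After the factor $\Phi_1^J$ has been applied, the point lies in $\Sigma_J$. The later factors correspond to larger sets, so they fix it, again by Lemma \ref{system}(2). Since $w_j(x)>0$ for $j\in J$, it follows from \eqref{thin} that $\Phi_1(x)\in\mathcal N$.

The same formulas, applied to the lifts of the $H_J$, define a lift of $\Phi$ to $X'$. It is stationary on $\Sigma'$, maps each $E_i$ into itself and commutes with automorphisms over $X$. We take for $H$ the homotopy $\Phi$ followed by the homotopy of Step 1.
\end{proof}

\section{Retractions of compact spaces}

If $X$ is not good, the interiors of affinoid domains do not cover it, and we cannot cut off the homotopies $H_J$ as above. Theorem \ref{jouanolou} provides global homotopies instead.

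\subsection{An affinoid polydisc bundle}

\begin{proof}[Proof of Theorem \ref{jouanolou}]
Fix $\varpi\in k$ with $0<|\varpi|<1$. Choose an admissible formal model of $X$ and a finite affine open covering $(\mathfrak U_i)$ of it (cf.\ \cite[Chapter 8]{Bos}). Let $\mathcal I_i$ be a coherent open ideal whose zero set is the complement of $\mathfrak U_i$. Let $\mathfrak X$ be the admissible blow-up of $\mathcal I=\prod\mathcal I_i$, and let $X_n$ be its reduction modulo $\varpi^{n+1}$.

The ideals $\mathcal I_i\cO_{\mathfrak X}$ are invertible. The canonical section $s_i$ of $(\mathcal I_i\cO_{\mathfrak X})^{-1}$ is non-vanishing exactly on the preimage of $\mathfrak U_i$. This preimage is covered by the affine charts of the blow-up. Each chart is the non-vanishing locus of a section $t$ of $\mathcal I\cO_{\mathfrak X}$ defined over $\mathfrak U_i$. On the quasi-compact and quasi-separated scheme $X_0$, the section $s_i^\nu t$ extends to a global section for large $\nu$. After one more multiplication by $s_i$, its non-vanishing locus is the chart. We obtain finitely many sections $\sigma_j$ of line bundles $\mathcal L_j$ on $X_0$ whose non-vanishing loci $U_j$ are affine and cover $X_0$.

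Following Jouanolou and Thomason, let $W_0$ be the subscheme $\sum_jc_j\sigma_j=1$ of the total space of $\bigoplus\mathcal L_j^{-1}$, where the $c_j$ are the tautological sections. It is Zariski locally on $X_0$ a product with an affine space $\mathbb A^m$. The global functions $c_j\sigma_j$ generate the unit ideal, and the non-vanishing locus of $c_j\sigma_j$ is a principal open subset of the affine scheme $W_0|_{U_j}$. Hence $W_0$ is affine.

The bundles and sections just used need not all lift to $\mathfrak X$, but the smooth morphism $W_0\to X_0$ does. Indeed, suppose it has been lifted to a smooth morphism $W_n\to X_n$. The obstruction to a smooth lifting over $X_{n+1}$ lies in the second cohomology group of a quasi-coherent sheaf on $W_n$ \cite[Theorem 8.5.9]{Ill}. This group vanishes because $W_n$ is affine. In the limit we obtain a smooth morphism $\mathfrak W\to\mathfrak X$, where $\mathfrak W$ is an affine admissible formal scheme.

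Let $\mathfrak U\subset\mathfrak X$ be an affine open subset over which $W_0$ is trivial. Lifting the fibre coordinates gives a morphism $\mathfrak W|_{\mathfrak U}\to\mathfrak U\times\widehat{\mathbb A}^m$. It is an isomorphism modulo $\varpi$, and hence an isomorphism by flatness. We take for $W$ the generic fibre of $\mathfrak W$.
\end{proof}

\begin{lem}\label{gauss}
The map $\pi$ has a continuous section $\iota$, and there is a strong deformation retraction of $W$ onto $\iota(X)$ over $X$.
\end{lem}

\begin{proof}
Realize $z\in W$ by a point with values in a large model $K$. The fibre of $\pi$ through this point is a closed unit polydisc over $K$. Let $z_t\in W$ be the image of the maximal point of the polydisc of radius $t$ centred at the given point. Automorphisms of the closed unit polydisc are isometries, so $z_t$ does not depend on the trivialization. In a trivialization, $z_t$ is given by the several variable form of the formula in \S\ref{fibres}. It is therefore continuous in $(z,t)$ over each member of a finite closed covering of $X$. The point $z_1$ is the Gauss point of the fibre of $\pi$. It defines $\iota$, and it is fixed by the homotopy.
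\end{proof}

\subsection{The skeleton of a compact space}

\begin{proof}[Proof of Theorem \ref{main compact}]
Let $V_j\subset X$ be the generic fibre of the open subset $U_j$ above. The non-vanishing locus of a section of a line bundle on an affine scheme is affine, so all the $V_J$ are affinoid. Apply Lemma \ref{system} with $\phi$ the identity, and put $\Sigma=\bigcup_J\Sigma_J$. This is a compact skeleton of dimension at most $\dim X$. We first show that $\Sigma\to X$ is a homotopy equivalence.

Choose a monotone retraction of $W$ onto a basic skeleton $\Sigma_W$ which is adapted to all the $\pi^{-1}(V_j)$, and let $\tau$ be its final map. For a union $V$ of sets $V_J$, put $Q_V=\Sigma_W\cap\pi^{-1}(V)$. By Lemma \ref{gauss}, $\tau\circ\iota$ restricts to a homotopy equivalence $V\to Q_V$.

Say that $V$ is \emph{correct} if $\Sigma\cap V\to V$ is a homotopy equivalence. This holds if and only if $\Sigma\cap V\to Q_V$ is one. Both $\Sigma\cap V$ and $Q_V$ are subcomplexes of fixed finite complexes, and their formation commutes with unions and intersections. By the gluing lemma for homotopy equivalences, if $V$, $V'$ and $V\cap V'$ are correct then so is $V\cup V'$. Consequently the union of a family of correct sets which is stable under intersection is correct.

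We prove that $V_L$ is correct by descending induction on $L$. Let $V^*$ be the union of the $V_J$ with $J\supsetneq L$. It is correct by induction. Since $\Sigma_J\cap V_L\subset\Sigma_{J\cup L}$, we have
\[
\Sigma\cap V_L=\Sigma_L\cup(\Sigma\cap V^*),
\]
and the two sets on the right meet in $\Sigma_L\cap V^*$. The homotopy $H_L$ retracts $V^*$ onto $\Sigma_L\cap V^*$. As $V^*$ is correct, the inclusion of complexes $\Sigma_L\cap V^*\subset\Sigma\cap V^*$ is a homotopy equivalence. Hence so is $\Sigma_L\subset\Sigma\cap V_L$. Since $\Sigma_L$ is a deformation retract of $V_L$, the set $V_L$ is correct. It follows that $X$ is correct.

Let $\psi:X\to\Sigma$ be a homotopy inverse of the inclusion. Its restriction to $\Sigma$ is homotopic to the identity. Now $\Sigma$ is a finite polyhedron and is closed in the compact Hausdorff space $X$. By Borsuk's homotopy extension theorem, $\psi$ is homotopic to a map which is the identity on $\Sigma$. This map is a retraction, and as a self-map of $X$ it is homotopic to the identity. Thus $\Sigma$ is a deformation retract of $X$.

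Suppose finally that $k$ has a countable dense subset. Then $W$ is compact and metrizable. Given an open covering $\mathcal U$ of $W$, there is a tuple $f$ of functions such that each fibre of $|f|$ lies in a member of $\mathcal U$. A monotone retraction preserving $f$ deforms the identity of $W$ to a map which factors through a finite polyhedron, and each of its paths lies in a member of $\mathcal U$. By Hanner's criterion \cite{Han}, the existence of such homotopies for every $\mathcal U$ implies that $W$ is an absolute neighbourhood retract. So is its retract $X$. The closed embedding of absolute neighbourhood retracts $\Sigma\subset X$ is then a cofibration \cite[Chapter IV]{Hu}. A cofibration which is a homotopy equivalence is the inclusion of a strong deformation retract.
\end{proof}

\end{document}
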